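\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\ZZ{\mathbb Z}
\def\Z{\mathcal Z}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\Col{\mathcal C}
\def\id{\operatorname{id}}
\def\rk{\operatorname{rk}}
\def\her{\operatorname{her}}
\def\Ped{\operatorname{Ped}}
\def\diag{\operatorname{diag}}
\def\dn{\dim_{\rm nuc}}
\def\lra{\longrightarrow}
\def\ra{\rightarrow}
\def\tJ{\tilde J}
\def\tE{\tilde E}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Extensions with arbitrary quotient]{The Nuclear Dimension of Extensions\\ with Arbitrary Quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nuclear dimension of an extension of separable $C^*$-algebras is shown to be
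the maximum of the nuclear dimensions of the ideal and the quotient whenever the
ideal is simple, or has real rank zero, or has a composition series with
subquotients of these two kinds. Nothing is assumed about the quotient or the
Busby invariant. The reason is that finitely coloured approximations lift through
such ideals with no extra colour and no loss of accuracy. It follows that a
separable $C^*$-algebra with finitely many ideals has nuclear dimension $0$, $1$
or $\infty$, and that doubling a noncommutative space along its boundary does not
raise the dimension when the interior is an ideal of the above type.
\end{abstract}

\maketitle

\addtocounter{section}{-1}

\section{Introduction}

Noncommutative spaces are seldom given in one piece. Most of them are assembled
from an open part and a closed part, that is, from an extension
$$ 0 \lra J \lra E \lra B \lra 0. $$
The noncommutative balls of Hong and Szyma\'nski \cite{hs} are a case in point,
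with $J$ the interior and $B$ the boundary. So are the quantum spheres which these
authors obtain by gluing two balls, and whose isomorphism class depends on the
gluing map. In \cite{hs}, the `dimension' of such a space is a label inherited
from its classical limit. An intrinsic notion is provided by the nuclear dimension
of Winter and Zacharias \cite{wz}, and a basic question is whether it obeys the
sum theorem of classical dimension theory:
\begin{equation}\label{max}
\dn E=\max\{\dn J,\ \dn B\}.
\end{equation}
The general estimate of \cite{wz} is $\dn E\leq\dn J+\dn B+1$. Formula (\ref{max})
is the subject of \cite[Question A]{ensw} and \cite[Problem LXXXII]{stw}.

The formula holds for quasidiagonal extensions \cite{rst}, where the two parts can
be separated by projections. Already for the Toeplitz algebra it remained open for
ten years, until the work of Brake and Winter \cite{bw}. It was then established
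for the Cuntz--Toeplitz algebras \cite{ct}, for extensions of $C(X)$ by the compact
operators \cite{gt}, for full extensions of ${\mathcal O}_\infty$-stable algebras
by stable AF algebras \cite{ev}, and for essential extensions of $C(X)$ by stable
Kirchberg algebras \cite{ensw}. These proofs exploit the particular form of the
quotient, mostly through uniqueness theorems for maps defined on its cone. Very
recently, Evington, Faurot and Schafhauser \cite{efs} have treated extensions and
graph algebras by means of an auxiliary `faithful' nuclear dimension. In another
direction, the preprint \cite{oai} shows that a separable $C^*$-algebra of finite
nuclear dimension without elementary subquotients has nuclear dimension at most one.

Our aim is to prove (\ref{max}) under a hypothesis on the ideal alone. We show
that {\em formula {\em (\ref{max})} holds for every separable extension in which
$J$ has a composition series whose subquotients are simple or of real rank zero}
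(Theorem \ref{main}). The quotient is arbitrary, the ideal need not be stable or
contain a projection, and the extension need not be full, essential or
quasidiagonal. In particular, the problem is settled for all algebras of real rank
zero and for all algebras with finitely many ideals. What we prove is in fact
quantitative. If $\dn J\leq n$, then the accuracy with which a given finite subset
of a unital nuclear $E$ can be approximated using $n+1$ colours is exactly the
same as for its image in $B$.

In Section 1, we isolate a property of $J$ which makes such lifting possible, and
we show that the lifting can be iterated transfinitely. The task is to fuse one
colour coming from the quotient with one colour coming from the ideal, although
their ranges overlap.

In Section 2, this is done for ideals of real rank zero (Theorem \ref{rrzero}).
As in \cite{bw}, the main tool is Lin's theorem on almost commuting matrices
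\cite{lin}. We apply it to the weights of the two colours, rather than to
generators of the quotient.

Section 3 deals with simple ideals (Theorem \ref{simple}). Here there may be no
projections to cut with. We cut instead along tracially negligible boundaries,
and show that the cut can be undone by an approximate unitary equivalence. Three
known devices enter: splitting the unit of the Jiang--Su algebra as $u+(1-u)$
\cite{bbstww}, excision in small central sequences \cite{ms}, and shifting along a
discretized homotopy \cite{voi}.

Finally, in Sections 4 and 5, we deduce the main theorem and apply it. The
trichotomy $\dn E\in\{0,1,\infty\}$, known for simple algebras \cite{cetww,ce}, is
extended to all separable algebras with the descending chain condition on ideals
(Corollary \ref{trichotomy}); elementary subquotients are allowed, and \cite{oai}
is not used. We then return to the doubles and quantum double suspensions of
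\cite{hs}. We do not prove (\ref{max}) for arbitrary ideals; see Remark
\ref{open}.


\section{Coloured maps and their lifting}

Ideals are closed and two-sided, `c.p.' means completely positive, and $\her(x)$
is the hereditary subalgebra generated by $x\geq0$. We fix a free ultrafilter
$\omega$ on the natural numbers and regard a $C^*$-algebra $D$ as the subalgebra
of constant sequences in its ultrapower $D_\omega$. For $t>0$, we denote by $f_t$
the continuous function which is $0$ on $(-\infty,t/2]$, $1$ on $[t,\infty)$, and
affine in between. We use Kirchberg's $\varepsilon$-test \cite[Lemma 3.1]{kr}:
countably many conditions of the form $\lim_\omega g_m(x_m)=0$, with $g_m\geq0$,
are satisfied by a single sequence $(x_m)$ as soon as any finitely many of them
can be satisfied to within any $\varepsilon>0$. In Sections 1--3, $A$ denotes a
separable, unital, nuclear $C^*$-algebra.

\subsection{Monochrome maps}

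Let $F$ be a finite dimensional $C^*$-algebra, and let $\varphi:F\ra D$ be a
contractive c.p. map of order zero. We need the following facts.
\begin{description}
\item[(O1)] We have $\varphi=\varphi(1)\pi$, where $\pi:F\ra D^{**}$ is a
$*$-homomorphism commuting with $\varphi(1)$. For positive $g\in C_0(0,1]$, the
map $g(\varphi)=g(\varphi(1))\pi$ has order zero and takes values in $D$ \cite{wz0}.
\item[(O2)] The map $\varphi$ lifts along every surjection onto $D$ to a
contractive c.p. map of order zero, because the cone over $F$ is projective
\cite{lor}.
\item[(O3)] If $h\in D$ is a positive contraction and
$\|\varphi(1)(1-h)\|\leq\delta\leq1/16$, then there is a contractive c.p. map
$\varphi':F\ra\her(h)$ of order zero with
$\|\varphi'(x)-\varphi(x)\|\leq8\delta^{1/2}\|x\|$ for $x\geq0$; see
\cite[Lemma 3.6]{kw} and the proof of \cite[Proposition 2.5]{wz}.
\end{description}

We call a map $A\ra D$ {\em monochrome} if it is of the form $\varphi\psi$, where
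$F$ is finite dimensional, $\psi:A\ra F$ is c.p., and $\varphi:F\ra D$ is c.p. of
order zero. After rescaling on each matrix summand of $F$, we may and do assume
that $\varphi$ is isometric. Then $\|\psi\|=\|\varphi\psi(1)\|$. Let $\Col_n(A,D)$
be the point-norm closure of the set of sums of $n+1$ monochrome maps. In view of
the above normalization, the definition of nuclear dimension \cite{wz} reads
$$ \dn A\leq n \quad\Longleftrightarrow\quad \id_A\in\Col_n(A,A). $$

A map $A\ra D_\omega$ is {\em $\omega$-monochrome} if it is induced by a bounded
sequence of monochrome maps $A\ra D$. This class is closed under conjugation by
unitaries and, by the $\varepsilon$-test, under point-norm limits. By (O2), it
contains all monochrome maps into $D_\omega$. If a map $A\ra D$ is a point-norm
limit of sums of $n+1$ $\omega$-monochrome maps, then it belongs to $\Col_n(A,D)$.

\begin{lemm}\label{orthogonal}
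If $\Lambda,\Lambda':A\ra D_\omega$ are $\omega$-monochrome and
$\Lambda(1)\Lambda'(1)=0$, then $\Lambda+\Lambda'$ is $\omega$-monochrome.
\end{lemm}
\begin{proof}
Let $\Lambda$ be induced by $(\varphi_m\psi_m)$, and let $\delta>0$ be small.
Compress $\psi_m$ by the spectral projection $p_m$ of $\psi_m(1)$ for
$[\delta,\infty)$, and restrict $\varphi_m$ to the corresponding corner. This
changes $\psi_m$ by at most $2(\delta\|\psi_m\|)^{1/2}$ in norm. The element
$y=(\varphi_m(p_m))$ satisfies $y\leq\delta^{-1}\Lambda(1)$. Doing the same for
$\Lambda'$, we get $y'$ with $yy'=0$. Lift $f_\delta(y)$ and $f_\delta(y')$ to
sequences of positive contractions with $h_mh'_m=0$. Since
$\|y(1-f_\delta(y))\|\leq\delta$, fact (O3) moves $\varphi_m$ into $\her(h_m)$ at a
cost of $O(\delta^{1/2})$, for $\omega$-almost all $m$. Likewise, $\varphi'_m$ is
moved into $\her(h'_m)$. Two order zero maps with orthogonal ranges add up to an
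order zero map on the direct sum. Now let $\delta\ra0$.
\end{proof}

If $J$ is separable and $\dn J\leq n$, then there are contractive c.p. maps
$\psi_{j,m}$ from $J$ to finite dimensional algebras, and contractive order zero
maps $\varphi_{j,m}$ back to $J$, such that the induced maps
\begin{equation}\label{sigma}
\sigma_j=(\varphi_{j,m}\psi_{j,m})_m:J\ra J_\omega, \qquad j=0,\ldots,n,
\end{equation}
add up to the inclusion.

\begin{lemm}\label{bimodule}
If $J$ is an ideal of $E$, then $\sigma_j(xy)=x\sigma_j(y)$ and
$\sigma_j(yx)=\sigma_j(y)x$ for all $x\in E$ and $y\in J$.
\end{lemm}
\begin{proof}
Represent $E_\omega$ faithfully on a Hilbert space $H$. The map $\sigma_j$ is
dominated in the c.p. order by the representation of $J$ on $\overline{JH}$. By
Arveson's Radon--Nikodym theorem \cite[Theorem 1.4.2]{arv}, we have
$\sigma_j(y)=T_jy$, where $T_j$ is supported on $\overline{JH}$ and commutes with
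$J$. Such an operator commutes with $E$.
\end{proof}

\subsection{Lifting through an ideal}

We say that a separable $C^*$-algebra $J$ has {\em property} $(P_n)$ if the
following holds. Whenever $A$ and $E$ are separable, unital and nuclear, $J$ is an
ideal of $E$, $\Phi:A\ra E$ is a sum of $n+1$ monochrome maps, and $\Gamma:A\ra J$
is c.p., we have
$$ \Phi+\Gamma\in\Col_n(A,E). $$

For an ideal $I$ of $E$, let $\pi_I:E\ra E/I$ be the quotient map. Given a finite
set $\F\subseteq E$, the best error attainable with $n+1$ colours modulo $I$ is
$$ \epsilon_n(\F,I)=\inf\Big\{\max_{a\in\F}\|\Phi(a)-\pi_I(a)\|:
   \Phi\in\Col_n(E,E/I)\Big\}. $$
Clearly, this number does not increase when $I$ is enlarged. A {\em composition
series} of $J$ is an increasing family of ideals $(J_\lambda)_{\lambda\leq\kappa}$,
indexed by ordinals, such that $J_0=0$, $J_\kappa=J$, and
$J_\lambda=\overline{\bigcup_{\mu<\lambda}J_\mu}$ at limit ordinals. Its
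{\em subquotients} are the algebras $J_{\lambda+1}/J_\lambda$.

\begin{prop}\label{lifting}
Let $E$ be separable, unital and nuclear. Let $J$ be an ideal of $E$ with a
composition series whose subquotients have property $(P_n)$. Then
$\epsilon_n(\F,0)=\epsilon_n(\F,J)$ for every finite set $\F\subseteq E$.
\end{prop}
\begin{proof}
We show by transfinite induction that $\epsilon_n(\F,J_\lambda)$ does not depend
on $\lambda$. Let $\Phi=\sum_{j=0}^n\varphi_j\psi_j:E\ra E/J_\lambda$ be a sum of
monochrome maps. By (O2), each $\varphi_j$ lifts to an order zero map
$\tilde\varphi_j$ into $E$. Put $\tilde\Phi=\sum_j\tilde\varphi_j\psi_j$.

If $\lambda$ is a limit ordinal, then $\|\pi_{J_\mu}(\tilde\Phi(a)-a)\|$ decreases
to $\|\Phi(a)-\pi_{J_\lambda}(a)\|$ as $\mu$ increases to $\lambda$. Hence
$\epsilon_n(\F,J_\lambda)=\inf_{\mu<\lambda}\epsilon_n(\F,J_\mu)$.

Now let $\lambda=\mu+1$, and write $\pi=\pi_{J_\mu}$. Let $(h_m)$ be an
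approximate unit of $J_\lambda/J_\mu$ which is quasicentral in $E/J_\mu$, and let
$h$ be its class in $(E/J_\mu)_\omega$. The maps $(1-h)\pi\tilde\varphi_j$ have
order zero, so they lift to sequences of order zero maps $\varphi_{j,m}$. By
$(P_n)$,
$$ \Phi_m=\sum_{j=0}^n\varphi_{j,m}\psi_j+h_m^{1/2}\pi(\,\cdot\,)h_m^{1/2} $$
belongs to $\Col_n(E,E/J_\mu)$. Moreover,
$$ \lim_\omega\|\Phi_m(a)-\pi(a)\|=\|(1-h)\pi(\tilde\Phi(a)-a)\|
   =\|\Phi(a)-\pi_{J_\lambda}(a)\|. $$
Thus $\epsilon_n(\F,J_\mu)\leq\epsilon_n(\F,J_\lambda)$, as required.
\end{proof}


\section{Ideals of real rank zero}

In this section, $J$ is an ideal of a separable unital $C^*$-algebra $E$. We
assume that $J$ has real rank zero and that $\dn J\leq n$.

\begin{lemm}\label{weights}
There are finite dimensional subalgebras $G_{j,m}\subseteq J$ and positive
contractions $k_j$ in $G_j=\prod_\omega G_{j,m}\subseteq J_\omega$, for
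$j=0,\ldots,n$, such that $k_j$ commutes with $E$, $k_jE\subseteq G_j$, and
$\sum_jk_jy=y$ for all $y\in J$.
\end{lemm}
\begin{proof}
Let $\varphi:M_d\ra J$ be a contractive order zero map, and put
$b=\varphi(e_{11})$. By (O1), $\her(\varphi(1))$ is isomorphic to
$M_d\otimes\her(b)$ in such a way that $\varphi(x)=x\otimes b$. Since $\her(b)$ has
real rank zero \cite{bp}, we can approximate $b$ by positive contractions in
$\her(b)$ with finite spectrum. Applying this to each matrix summand, we may
assume that the map $\varphi_{j,m}$ in (\ref{sigma}) takes values in a finite
dimensional subalgebra $G_{j,m}$ of $J$.

Let $h\in J$ be a positive contraction. By Lemma \ref{bimodule}, for $x\in E$ we
have $\sigma_j(h)x=\sigma_j(hx)\in G_j$ and $\|[\sigma_j(h),x]\|\leq\|[h,x]\|$.
Also, $\sum_j\sigma_j(h)=h$. Now let $h$ run through a quasicentral approximate
unit, and apply the $\varepsilon$-test to the subalgebras and the elements together.
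\end{proof}

\begin{lemm}\label{lincut}
Let $(G,k)$ be one of the pairs $(G_j,k_j)$, let $\varphi:F\ra E$ be a contractive
order zero map, and let $\delta>0$. Then there is a projection $p\in G$ which
commutes with the range of $(\varphi-2\delta)_+$ and satisfies
$$ f_\delta(k)p=p, \qquad \|(1-p)k\|\leq2\delta. $$
\end{lemm}
\begin{proof}
Consider a matrix summand of $F$ with matrix units $e_{st}$, and put
$b=\varphi(e_{11})$. The elements $k$ and $kb$ of $G$ are self-adjoint and commute.
Lin's theorem \cite{lin} states that almost commuting self-adjoint contractive
matrices are close to commuting ones, uniformly in the size of the matrices. Hence
$k$ and $kb$ lift to bounded sequences of commuting self-adjoint elements
$k_m,y_m\in G_{j,m}$. Let $q\in G$ be the class of their joint spectral
projections for the set $\{(\xi,\eta):\xi>\delta,\ \eta>\delta\xi\}$.

For any continuous $g$ and $t>0$, the element $f_t(k)g(b)$ is obtained by applying
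the continuous function $f_t(\xi)g(\eta/\xi)$ to the pair $(k,kb)$. Consequently,
\begin{equation}\label{sandwich}
f_\delta(k)q=f_\delta(b)q=q, \qquad f_{2\delta}(k)f_{2\delta}(b)(1-q)=0,
\end{equation}
and $q$ commutes with $k$ and with $f_\delta(k)b$, hence with $b$.

Put $v_s=f_\delta(\varphi)(e_{s1})$. The elements $v_sq=v_sf_\delta(k)q$ belong to
$G$, and they are partial isometries with initial projection $q$ and orthogonal
ranges. The projection $Q=\sum_sv_sqv_s^*$ commutes with $k$, and
$$ \varphi(e_{st})Q=v_sbqv_t^*=Q\varphi(e_{st}). $$
The projections $Q$ attached to different summands of $F$ are orthogonal. Their
sum $p'$ commutes with $k$ and with $\varphi(F)$, and $f_\delta(k)p'=p'$. Put
$\varphi'=(\varphi-2\delta)_+$. Since $\varphi'(e_{ss})=v_s(b-2\delta)_+v_s^*$, the
last identity in (\ref{sandwich}) gives
\begin{equation}\label{away}
\varphi'(1)f_{2\delta}(k)(1-p')=0.
\end{equation}

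Lift $p'$ to projections $p'_m\in G_{j,m}$, and let $p''\leq1-p'$ be the class of
the spectral projections of $(1-p'_m)k_m(1-p'_m)$ for $(2\delta,\infty)$. Then
$f_{2\delta}(k)p''=p''$ and $\|(1-p'-p'')k\|\leq2\delta$. By (\ref{away}), we have
$\varphi'(1)p''=0$. Thus $p=p'+p''$ has the required properties.
\end{proof}

\begin{theo}\label{rrzero}
A separable $C^*$-algebra of real rank zero and of nuclear dimension at most $n$
has property $(P_n)$.
\end{theo}
\begin{proof}
Let $\Phi=\sum_{j=0}^n\varphi_j\psi_j$ and $\Gamma$ be as in $(P_n)$. In
$E_\omega$, we have $\Phi+\Gamma=\sum_j(\varphi_j\psi_j+k_j\Gamma)$. It suffices to
show that each summand is $\omega$-monochrome. Drop the index $j$, take $p$ from
Lemma \ref{lincut}, and put $\varphi'=(\varphi-2\delta)_+$. Up to an error of
$2\delta\|\psi\|+4\delta\|\Gamma\|$, the map $\varphi\psi+k\Gamma$ equals
$$ (1-p)\varphi'\psi\;+\;p(\varphi'\psi+k\Gamma)p. $$
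The first term is monochrome, since $p$ commutes with $\varphi'(F)$. The second
term is c.p., and it takes values in $G$ because $pE=pf_\delta(k)E\subseteq G$. By
the Choi--Effros theorem \cite{che}, it lifts to c.p. maps into the finite
dimensional subalgebras $G_{j,m}$, so it is $\omega$-monochrome. The two terms are
orthogonal. Apply Lemma \ref{orthogonal} and let $\delta\ra0$.
\end{proof}


\section{Simple ideals}

Let $\Z$ be the Jiang--Su algebra. The goal of this section is the following.

\begin{theo}\label{simple}
A separable, simple, nuclear, $\Z$-stable $C^*$-algebra has property $(P_n)$ for
every $n\geq1$.
\end{theo}

Let $J$ be such an algebra. We use two known facts about it. Firstly,
$\dn J\leq1$ \cite{cetww,ce}. Secondly, $J$ has strict comparison, which we need in
the following form \cite{ror,ers,haa}. If $x,y\geq0$, $y\neq0$, and
$2d_\tau(x)\leq d_\tau(y)$ for every densely defined lower semicontinuous trace
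$\tau$, then $x$ is Cuntz subequivalent to $y$. Here
$d_\tau(x)=\lim_l\tau(x^{1/l})$. If there is no nonzero trace of this kind, then
$J$ is purely infinite, so it has real rank zero \cite{zh} and Theorem \ref{rrzero}
applies. We therefore assume that such a trace exists.

Let $J$ be an ideal of a separable, unital, nuclear algebra $E$. Put
$\Z^\infty=\Z\otimes\Z\otimes\cdots\cong\Z$ and
$$ J_r=J\otimes\Z^{\otimes r}, \qquad \tJ=J\otimes\Z^\infty, \qquad
   \tE=E\otimes1+\tJ, \qquad M=(E\otimes\Z^\infty)_\omega. $$
We identify $E$ with $E\otimes1$. The algebras $J_r$ and $\tJ$ are isomorphic to
$J$, and $\tJ_\omega$ is an ideal of $M$.

\begin{lemm}\label{transfer}
If $\Phi\in\Col_n(A,\tE)$ takes values in $E$, then $\Phi\in\Col_n(A,E)$.
\end{lemm}
\begin{proof}
The first factor embedding $J\ra\tJ$ is approximately unitarily equivalent to an
isomorphism \cite[Theorem 2.2]{tw}. Hence there is a $*$-homomorphism
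$\eta:\tJ\ra J_\omega$ which is the identity on $J$. As $J\tJ$ is dense in $\tJ$,
the map $\eta$ is $E$-bilinear. Thus $x+y\mapsto x+\eta(y)$, for $x\in E$ and
$y\in\tJ$, is a $*$-homomorphism $\tE\ra E_\omega$ fixing $E$. Compose the
approximants of $\Phi$ with it and use (O2).
\end{proof}

\subsection{Negligible elements}

Fix a nonzero positive element $b$ of the Pedersen ideal $\Ped(\tJ)$, and let $\T$
be the set of densely defined lower semicontinuous traces on $\tJ$ with
$d_\tau(b)=1$. Every nonzero trace of this kind is a multiple of one in $\T$. Since
$\tJ$ is simple, $\Ped(\tJ)$ is contained in every nonzero algebraic ideal. Hence
$\sup_\T d_\tau(x)<\infty$ for positive $x\in\Ped(\tJ)$, and $\inf_\T d_\tau(y)>0$
for every nonzero positive $y\in\tJ$. For $x\in\tJ$, put
$$ \rk(x)=\sup_{\tau\in\T}d_\tau(x^*x), \qquad
   \langle x\rangle=\inf\{\|x-y\|+\rk(y):y\in\tJ\}. $$
The function $\langle\,\cdot\,\rangle$ is subadditive, is dominated by the norm, and
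does not increase under multiplication by contractions from $E\otimes\Z^\infty$.
Therefore
$$ \N=\{(x_m)\in\tJ_\omega:\lim_\omega\langle x_m\rangle=0\} $$
is an ideal of $M$. Taking $y=(x-t)_+$, we see that
\begin{equation}\label{chebyshev}
\langle x\rangle\leq2t \quad\text{if}\quad x\geq0 \;\;\text{and}\;\;
\sup_{\tau\in\T}\tau(x)\leq t^2.
\end{equation}

\begin{lemm}\label{units}
For every separable $C^*$-subalgebra $S\subseteq M$, there is a positive
contraction $z\in\N$ which commutes with $S$ and acts as a unit on $S\cap\N$.
\end{lemm}
\begin{proof}
Apply the $\varepsilon$-test to a quasicentral approximate unit of the ideal
$S\cap\N$ of $S$, including $\lim_\omega\langle z_m\rangle=0$ among the conditions.
\end{proof}

\begin{lemm}\label{comparison}
Let $y\in\tJ$ be nonzero and positive, and let $x\in\tJ_\omega$ be positive with
$x-y\in\N$. For every positive contraction $z\in\N$ and every $\varepsilon>0$,
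there is a contraction $s\in\overline{xM}\cap\N$ with $\|s^*s-z\|\leq2\varepsilon$.
\end{lemm}
\begin{proof}
Decreasing $\varepsilon$, we may assume that
$\theta=\inf_\T d_\tau((y-2\varepsilon)_+)>0$. Choose positive lifts $(x_m)$ and
$(z_m)$. For $\omega$-almost all $m$, there is a self-adjoint $r_m$ with
$\rk(r_m)<\theta/2$ and $\|y-x_m-r_m\|<\varepsilon$. Then
$\|y-(x_m-\varepsilon)_+-r_m\|<2\varepsilon$, so $(y-2\varepsilon)_+$ is Cuntz
subequivalent to $(x_m-\varepsilon)_++|r_m|$. Thus
$d_\tau((x_m-\varepsilon)_+)\geq\theta/2$ for all $\tau\in\T$. In the same way,
$\rk((z_m-\varepsilon)_+)<\theta/4$ for $\omega$-almost all $m$. By strict
comparison, there are $s_m$ with $s_m^*s_m=(z_m-2\varepsilon)_+$ and
$s_ms_m^*\in\her((x_m-\varepsilon)_+)$. Their class $s$ satisfies
$f_\varepsilon(x)s=s$ and $s^*s=(z-2\varepsilon)_+\in\N$.
\end{proof}

By \cite[Theorem 2.1]{ror}, $\Z$ contains a positive contraction whose
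distribution with respect to the unique trace is Lebesgue measure on $[0,1]$. A
copy $\zeta$ of this element in one tensor factor of $\Z^\infty$ will be called a
{\em coordinate}. Suppose that this factor comes after the $r$-th one, and let
$x\in\Ped(J_r)$ be positive. Each $\tau\in\T$ is bounded on $\her(x)$, so
uniqueness of the trace on $\Z$ gives
\begin{equation}\label{fubini}
\tau(X(\zeta))=\int_0^1\tau(X(s))\,ds \qquad\text{for}\;\;
X\in C([0,1],\overline{xJ_rx}).
\end{equation}
In particular, let $y\in E\otimes\Z^{\otimes r}$ be self-adjoint, let $\lambda>0$,
and let $g:\R\ra[0,1]$ be continuous and supported in an interval of length
$\gamma$. Then
\begin{equation}\label{average}
\tau\big(x^{1/2}g(y-\lambda\zeta)x^{1/2}\big)\leq\gamma\lambda^{-1}\tau(x).
\end{equation}

\subsection{The two cuts}

Estimate (\ref{average}) allows us to take spectral projections up to negligible
errors.

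\begin{lemm}\label{threshold}
Let $y\in M$ be self-adjoint, let $x\in\tJ_\omega$ be positive, and let $s<t$.
There is a positive contraction $P\in M$ commuting with $y$ such that
$(P-P^2)x\in\N$ and, for continuous $g$,
$$ g(y)P=0 \;\;\text{if}\;\; g|_{[s,\infty)}=0, \qquad
   g(y)(1-P)=0 \;\;\text{if}\;\; g|_{(-\infty,t]}=0. $$
If $y\in E$, then $P$ may be chosen to commute with $E\cap\{y\}'$.
\end{lemm}
\begin{proof}
Choose self-adjoint lifts $y_m\in E\otimes\Z^{\otimes r_m}$, constant if $y\in E$,
and positive lifts $x_m\in\Ped(J_{r_m})$. Let $\zeta_m$ be a coordinate in a later
factor. With $\lambda=(t-s)/2$, put $P_m=f_{\gamma_m}(y_m-s-\lambda\zeta_m)$, where
$0<\gamma_m<\lambda$ and $\gamma_m\sup_\T\tau(x_m)\ra0$. By (\ref{chebyshev}) and
(\ref{average}), the class $P$ satisfies $x^{1/2}(P-P^2)x^{1/2}\in\N$, whence
$(P-P^2)x\in\N$. The other properties follow by functional calculus.
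\end{proof}

The first cut separates the part of an order zero map which lies in the ideal
from the rest. It is a tracial form of the Weyl--von Neumann argument.

\begin{lemm}\label{outercut}
Let $\varphi:F\ra E$ be a contractive order zero map, and let $e\in\tJ_\omega$ be
positive. There is a positive contraction $p\in\tJ_\omega$ such that $p-p^2$,
$(1-p)e$, and all commutators $[p,\varphi(a)]$, $a\in F$, belong to $\N$.
\end{lemm}
\begin{proof}
Let $y\in\tJ_\omega$ be positive. Lemma \ref{threshold}, with $x=f_\delta(y)$,
$s=\delta$ and $t=2\delta$, yields an element $P=xP$ of $\her(y)$ which is a
projection modulo $\N$ and satisfies $\|(1-P)y\|\leq2\delta$. Hence every
hereditary subalgebra of $\tJ_\omega/\N$ has an approximate unit of projections.

Now put $y=\varphi(1)$ and fix an integer $L\geq2$. For $l=1,\ldots,L-1$, take
$P_l$ from Lemma \ref{threshold} with $x=e$, $s=l/L$ and $t=(l+\frac12)/L$. Put
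$P_L=0$. Then $P_lP_{l+1}=P_{l+1}$, and the $P_l$ are central in the algebra
$S=C^*(1,\varphi(F),P_1,\ldots,P_L)$. Let $H$ be the hereditary subalgebra of
$\tJ_\omega/\N$ generated by the image of $SeS$. The algebra $S$ acts on $H$ by
multipliers, and the $P_l$ act as projections. Thus, in the multiplier algebra of
$H$, the maps
$$ \pi_l(a)=f_{1/L}(\varphi)(a)(P_l-P_{l+1}), \qquad l=1,\ldots,L-1, $$
are $*$-homomorphisms with orthogonal ranges, and
$\|\varphi(a)-\sum_l(l/L)\pi_l(a)\|\leq2\|a\|/L$.

Let $D$ be the finite dimensional algebra generated by $1$ and these ranges. The
relative commutant $H\cap D'$ contains an approximate unit of $H$, by averaging
over the unitary group of $D$. It is isomorphic to a direct sum of corners of $H$,
so it has an approximate unit of projections. Hence there is a projection in
$H\cap D'$ which acts as a unit on the image of $e$ to within $1/L$. It commutes
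with the image of $\varphi(a)$ to within $4\|a\|/L$. Lift it to a positive
contraction in $\tJ_\omega$. Since $\lim_\omega\langle x_m\rangle$ is at most the
norm of $(x_m)$ modulo $\N$, the $\varepsilon$-test completes the proof.
\end{proof}

The second cut takes place inside the ideal. It makes the two colours of $\tJ$
orthogonal, at a negligible cost.

\begin{lemm}\label{innercut}
Let $S\subseteq\tJ_\omega$ be a separable $C^*$-subalgebra, and let $Y:A\ra S$ be
c.p. There are orthogonal positive contractions $q_0,q_1\in\tJ_\omega$ commuting
with $S$ such that $(1-q_0-q_1)S\subseteq\N$ and the maps $q_0Y$, $q_1Y$ are
$\omega$-monochrome.
\end{lemm}
\begin{proof}
By the Choi--Effros theorem, $Y$ lifts to a bounded sequence of c.p. maps into
$\tJ$. A diagonal argument therefore reduces the lemma to the following claim.

{\em Given a finite set $\mathcal S\subseteq\tJ$ of positive contractions and
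$\delta>0$, there are positive contractions $q_0,q_1\in\tJ$ and monochrome maps
$X_0,X_1:\tJ\ra\tJ$ such that $\|q_0q_1\|<\delta$ and, for $x\in\mathcal S$,}
$$ \|q_ix-X_i(x)\|<\delta, \qquad \|xq_i-X_i(x)\|<\delta, \qquad
   \langle(1-q_0-q_1)x\rangle<\delta. $$

After a small perturbation, we may assume that $\mathcal S\subseteq\Ped(J_r)$ and
that a positive contraction $e\in J_r$ acts as a unit on $\mathcal S$. It suffices
to define $X_i$ on $J_r$, since there is a conditional expectation $\tJ\ra J_r$.
Let $\zeta$ and $\zeta'$ be coordinates in the factors $r+1$ and $r+2$. Put
$\zeta_0=\zeta$ and $\zeta_1=1-\zeta$. Fix $\gamma>0$ such that
$2\gamma\tau(x)<(\delta/8)^2$ for all $x\in\mathcal S$ and $\tau\in\T$, and put
$g(t)=1-f_\gamma(t)-f_\gamma(-t)$.

{\em Step 1.} Take $\sigma_0,\sigma_1$ as in (\ref{sigma}) for the algebra $J_r$,
and put $k_i=\sigma_i(e)$. By Lemma \ref{bimodule}, $k_i$ commutes with $e$, and
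$k_ix=xk_i=\sigma_i(x)$ for $x\in\mathcal S$. As $k_0+k_1=e$, the elements $k_0$
and $k_1$ commute. Define
$$ p_i=f_\gamma(k_i-\zeta_i), \qquad
   a_i=\big(f_\gamma(k_i-\zeta_i)/k_i\big)^{1/2}. $$
These are continuous functions of the pair $(k_i,\zeta)$ which vanish where
$k_i\leq\gamma/2$. Since $k_0+k_1\leq1$ and $(k_0+k_1)x=x$, for $x\in\mathcal S$ we
get
\begin{equation}\label{relations}
\begin{gathered}
p_0p_1=0, \qquad p_ix=xp_i=a_i\sigma_i(x)a_i, \\
(1-p_0-p_1)x=x^{1/2}g(k_0-\zeta)x^{1/2}.
\end{gathered}
\end{equation}
Now replace $\sigma_i$ by a single term $\varphi_i\psi_i$ of its defining sequence,
with $\varphi_i:F_i\ra J_r$, and define $k_i,p_i,a_i$ by the same formulae. We
choose this term so that the identities (\ref{relations}) hold to within
$\delta/4$. By (\ref{chebyshev}) and (\ref{average}),
$\langle(1-p_0-p_1)x\rangle<\delta/2$ for $x\in\mathcal S$.

{\em Step 2.} Fix $i$. The element $p_i\in\Ped(J_{r+1})$ and the range of the c.p.
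map $X'=a_i\varphi_i\psi_i(\,\cdot\,)a_i$ lie in
$C^*(\varphi_i(F_i))\otimes C^*(1,\zeta)$. By (O1), this algebra is a finite direct
sum of algebras $C_0(\Omega,M_d)$, where $\Omega=\Sigma\times[0,1]$ and $\Sigma$ is
relatively closed in $(0,1]$. We carry out the following construction on each
summand.

Let $\chi:\R\ra[0,1]$ be continuous and $1$-periodic, zero near $\ZZ$, and such that
$\int_0^1(1-\chi)\leq\gamma'$. Let $\chi_l$ be the function equal to $\chi$ on
$[l,l+1]$ and to $0$ elsewhere. For a large integer $N$ and $(s,t)\in\Omega$, put
$$ h_{l,l'}(s,t)=\chi_l(Ns+\zeta')\chi_{l'}(Nt+\zeta'), \qquad
   h=\sum_{l,l'}h_{l,l'}. $$
Then $h$ is a positive central contraction in the multiplier algebra of
$C_0(\Omega,M_d)\otimes C^*(1,\zeta')$. Set $q_i=hp_i$. By (\ref{fubini}),
$\tau(p_i-q_i)\leq2\gamma'\tau(p_i)$, so $\langle p_i-q_i\rangle<\delta/4$ if
$\gamma'$ is small. Moreover, $\|q_0q_1\|\leq\|p_0p_1\|<\delta$, and both $q_ix$ and
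$xq_i$ are within $\delta/4$ of $hX'(x)$.

It remains to approximate $hX'$ on $\mathcal S$ by a monochrome map. The finitely
many nonzero $h_{l,l'}$ are mutually orthogonal, and each is supported in a square
of side $2/N$. Choose a point $\xi_{l,l'}\in\Omega$ at which $h_{l,l'}$ is nonzero.
For $l\geq2$, the function $h_{l,l'}$ vanishes where $s\leq1/N$, so it belongs to
$C_0(\Omega)\otimes C^*(1,\zeta')$. Therefore
$$ X_i(x)=\sum_{l\geq2}\sum_{l'}X'(x)(\xi_{l,l'})\otimes h_{l,l'} $$
is monochrome. The omitted terms are supported where $s\leq2/N$. The functions
$X'(x)$ are uniformly continuous and tend to zero as $s\ra0$. Hence
$\|X_i(x)-hX'(x)\|\ra0$ as $N\ra\infty$, and the claim follows.
\end{proof}

\subsection{The colouring}

We now begin the proof of Theorem \ref{simple}. Only two colours of $\Phi$ will be
altered. Thus, let $\Gamma_0=\varphi\psi$ and $\Gamma_1$ be monochrome maps
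$A\ra E$, with $\varphi:F\ra E$, and let $\Gamma_2:A\ra J$ be c.p. We must show that
$\Gamma_0+\Gamma_1+\Gamma_2\in\Col_1(A,E)$.

Let $e\in J_\omega$ be the class of a quasicentral approximate unit. It commutes
with $E\otimes\Z^\infty$ and acts as a unit on $\tJ$. Let $u_0,u_1,u_2$ be
coordinates in the first three factors of $\Z^\infty$. Define c.p. maps
$A\ra\tE_\omega$ by
\begin{eqnarray*}
\Lambda_0 & = & (1-eu_0)\Gamma_0+eu_1\Gamma_1+eu_2\Gamma_2, \\
\Lambda_1 & = & eu_0\Gamma_0+(1-eu_1)\Gamma_1+e(1-u_2)\Gamma_2.
\end{eqnarray*}
Their sum is $\Gamma_0+\Gamma_1+\Gamma_2$. By Lemma \ref{transfer}, it is enough to
prove that both are $\omega$-monochrome. We do so for $\Lambda_0$. For $\Lambda_1$,
one interchanges the indices $0$ and $1$ and replaces $u_2$ by $1-u_2$.

The map $\Lambda_0$ factors through a $*$-homomorphism, as follows. Put
$$ C=\big\{c\in C([0,1]^3,E):c(t,0,0)\in C^*(1,\varphi(F))
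   \text{ for all } t\in[0,1]\big\}. $$
This algebra is separable and unital. It is nuclear, being an extension of nuclear
algebras. The elements $1-eu_0$, $eu_1$, $eu_2$ commute with each other and with
$E$, so substitution defines a unital $*$-homomorphism
$$ \rho:C\ra\tE_\omega, \qquad \rho(c)=c(1-eu_0,\,eu_1,\,eu_2). $$
We have $\Lambda_0=\rho\Theta$, where $\Theta:A\ra C$ is given by
$\Theta(a)(t_0,t_1,t_2)=\sum_it_i\Gamma_i(a)$. Note also that
$\varphi(F)\subseteq\rho(C)$.

\begin{prop}\label{cutting}
There is a positive contraction $z\in\N$ commuting with $\rho(C)$ such that
$(1-z)\Lambda_0$ is $\omega$-monochrome.
\end{prop}
\begin{proof}
Take $p$ from Lemma \ref{outercut}, for our $\varphi$ and $e$. For $c\in C$, the
difference $\rho(c)-c(1,0,0)$ belongs to $\her(e)$, on which $p$ acts as a unit
modulo $\N$. Since $c(1,0,0)\in C^*(1,\varphi(F))$, we get
$$ [p,\rho(c)]\in\N \quad\text{and}\quad (1-p)(\Lambda_0(a)-\Gamma_0(a))\in\N $$
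for all $c\in C$ and $a\in A$. Apply Lemma \ref{units} to $C^*(\rho(C),p)$ to obtain
$z_1$, and put
$$ w=(1-z_1)p, \qquad w'=(1-z_1)(1-p). $$
Then $w$ and $w'$ commute with $\rho(C)$, $ww'=0$, and
$w'\Lambda_0=(w'\varphi)\psi$. The last map is monochrome.

Next, apply Lemma \ref{innercut} to $S=C^*(w\rho(C))$ and $Y=w\Lambda_0$. Put
$$ z=z_1+(1-q_0-q_1)w\in\N. $$
Then $z\geq0$ and $1-z=q_0w+q_1w+w'$. These three positive summands are mutually
orthogonal and commute with $\rho(C)$. By Lemma \ref{orthogonal}, the map
$(1-z)\Lambda_0=q_0Y+q_1Y+w'\Lambda_0$ is $\omega$-monochrome.
\end{proof}

\subsection{Undoing the cut}

The coordinates $u_i$ were introduced so that $\rho$ contains a copy of every
relevant negligible map. To make this precise, consider the ideal
$$ K=\{c\in C:c(t)J=0 \text{ for all } t\in[0,1]^3\}. $$
Clearly, $\rho(K)\tJ_\omega=0$. On the constant elements $\tJ\subseteq\tJ_\omega$,
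the element $\rho(c)$ acts as the multiplier $c(1-u_0,u_1,u_2)$. The joint spectrum
of $u_0,u_1,u_2$ is the whole cube, so
\begin{equation}\label{faithful}
\rho(c)\tJ\subseteq\tJ \;\;\text{for all } c\in C, \qquad
\rho(c)\tJ\neq0 \;\;\text{for all } c\notin K.
\end{equation}

\begin{lemm}\label{copies}
Let $\gamma:C\ra\N$ be a c.p. map vanishing on $K$, and let $w\in\N$. Then there is
$v\in\N$ such that $wv=0$ and $v^*\rho(c)v=\gamma(c)$ for all $c\in C$.
\end{lemm}
\begin{proof}
By the $\varepsilon$-test, it suffices to obtain the last identity approximately,
on a given finite set containing $1$.

The maps $\gamma$ for which this is possible, for every $w$, are closed under
addition. Indeed, let $v$ be chosen for $\gamma$ and $w$. By Lemma \ref{units},
there is a positive contraction $w'\in\N$ commuting with $\rho(C)$ and acting as a
unit on $w$ and $v$. Let $v'$ be chosen for $\gamma'$ and $w'$. Then $w(v+v')=0$ and
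$v'^*\rho(c)v=v'^*w'\rho(c)v=0$, so $v+v'$ serves for $\gamma+\gamma'$.

As $C/K$ is nuclear, $\gamma$ is a point-norm limit of compositions of c.p. maps
$C/K\ra M_d\ra\N$. Factor the Choi matrix of the second map, and apply the
Krein--Milman and Kadison transitivity theorems to the first. This shows that
$\gamma$ is a point-norm limit of finite sums of maps of the form
\begin{equation}\label{pure}
c\longmapsto\sum_{i,j=1}^d\mu(c_i^*cc_j)\,y_i^*y_j,
\end{equation}
where $\mu$ is a pure state of $C/K$, $c_i\in C$ and $y_i\in\N$. So we may assume
that $\gamma$ is the map (\ref{pure}).

Let $\varepsilon>0$. By excision \cite{aap}, there is a positive contraction
$h\in C$, of norm one in $C/K$, such that $hc_i^*cc_jh$ is within $\varepsilon$ of
$\mu(c_i^*cc_j)h^2$ modulo $K$, for all $i,j$ and all $c$ in the given finite set.
Put $h'=(h-(1-\varepsilon))_+\notin K$. By (\ref{faithful}), there is a nonzero
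element $y=\rho(h')y_0\rho(h')\in\tJ$ with $y_0\in\tJ$ positive. Let $z\in\N$ be a
positive contraction commuting with $\rho(C)$ and acting as a unit on $w$ and on
all the $y_i$. Lemma \ref{comparison}, applied to $x=(1-z)y(1-z)$, gives a
contraction $s\in\N$ with $\|s^*s-z\|\leq2\varepsilon$ and
$s\in\overline{(1-z)\rho(h')M}$. Thus $ws=0$ and $\|\rho(h)s-s\|\leq\varepsilon$.
Put $v=\sum_i\rho(c_ih)sy_i$. Then $wv=0$, since $1-z$ commutes with $\rho(C)$ and
$w(1-z)=0$. Using $\rho(K)s=0$, we obtain
$$ v^*\rho(c)v=\sum_{i,j}y_i^*s^*\rho(hc_i^*cc_jh)sy_j
   =\sum_{i,j}\mu(c_i^*cc_j)\,y_i^*y_j+O(\varepsilon), $$
with a constant independent of $\varepsilon$.
\end{proof}

\begin{prop}\label{undoing}
Let $z\in\N$ be a positive contraction commuting with $\rho(C)$. Then $\Lambda_0$
and $(1-z)\Lambda_0$ are approximately unitarily equivalent in $\tE_\omega$.
\end{prop}
\begin{proof}
For $c\in C$ and $\lambda\in[0,1]$, put $c^\lambda(t)=c(\lambda t)$. The maps
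$c\mapsto c^\lambda$ form a continuous path of endomorphisms of $C$, each of which
preserves $K$. For $s\in[0,1]$, substituting $1-sz$ for $\lambda$ in the function
$\lambda\mapsto\rho(c^\lambda)$ defines a unital $*$-homomorphism
$\rho_s:C\ra C^*(z,\rho(C))$. The path $\rho_s$ is point-norm continuous, and
$$ \rho_0=\rho, \qquad \rho_1\Theta=(1-z)\Lambda_0, \qquad \rho_s(K)\tJ_\omega=0,
   \qquad \rho_s(c)-\rho(c)\in\her(z). $$
We show that $\rho$ and $\rho_1$ are approximately unitarily equivalent.

By Lemma \ref{units}, there are positive contractions $z',z''\in\N$ commuting with
$\rho(C)$ and satisfying $z'z=z$ and $z''z'=z'$. Fix an integer $L\geq1$ and put
$v_0=(z'')^{1/2}$. For $l=1,\ldots,L$ in turn, apply Lemma \ref{copies} to
$\gamma=z''\rho_{l/L}$ and $w=\sum_{i<l}v_iv_i^*$. We get $v_l\in\N$ with
$$ v_i^*v_l=0 \;\;\text{for}\;\; i\neq l, \qquad
   v_l^*\rho(c)v_l=z''\rho_{l/L}(c). $$
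Expanding $|\rho(c)v_l-v_l\rho_{l/L}(c)|^2$ shows that
$\rho(c)v_l=v_l\rho_{l/L}(c)$. Thus the row $V=(v_0,\ldots,v_L)$ and the matrix
$D(c)=\diag(\rho_{l/L}(c))_{l=0}^L$ satisfy
$$ V^*V=z''1_{L+1}, \qquad \rho(c)V=VD(c), \qquad V^*\rho(c)=D(c)V^*. $$

Let $R\in M_{L+1}$ be the cyclic shift. Take a path of unitary matrices from
$1_{L+1}$ to $R$, parametrized by $[0,1]$, and let $W$ be its value at $z'$. Since
$z''$ acts as a unit on the entries of $W-1$, the element $U=1+V(W-1)V^*$ is a
unitary in $\tE_\omega$. We have $[U,\rho(c)]=V[W,D(c)]V^*$, and therefore
$$ U\rho(c)U^*-\rho(c)=V\big(WD(c)W^*-D(c)\big)V^*. $$
Write $D(c)=\rho(c)1_{L+1}+\diag(\delta_0,\ldots,\delta_L)$, where
$\delta_l=\rho_{l/L}(c)-\rho(c)$. The first summand commutes with $W$. On the
second, $W$ acts as $R$, because $z'$ is a unit for each $\delta_l$. As
$\delta_0=0$, this gives
$$ WD(c)W^*-D(c)=\diag(\delta_L,\ \delta_0-\delta_1,\ \ldots,\
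   \delta_{L-1}-\delta_L). $$
Finally, $v_0\delta_Lv_0^*=\delta_L=\rho_1(c)-\rho(c)$ and $\|V\|\leq1$. Hence
$$ \|U\rho(c)U^*-\rho_1(c)\|\leq
   \max_{1\leq l\leq L}\|\rho_{l/L}(c)-\rho_{(l-1)/L}(c)\|, $$
and the right-hand side tends to zero as $L\ra\infty$.
\end{proof}

Propositions \ref{cutting} and \ref{undoing} show that $\Lambda_0$ is a point-norm
limit of unitary conjugates of an $\omega$-monochrome map. So $\Lambda_0$ is
$\omega$-monochrome, and the proof of Theorem \ref{simple} is complete.


\section{The nuclear dimension of extensions}

Call a separable $C^*$-algebra {\em admissible} if it has a composition series in
which each subquotient is simple or has real rank zero. Admissibility passes to
ideals, to finite direct sums, and to stably isomorphic algebras.

\begin{theo}\label{main}
Let $0\ra J\ra E\ra B\ra0$ be an extension of separable $C^*$-algebras. Let
$(J_\lambda)$ be a composition series of $J$ in which each subquotient is simple or
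has real rank zero, and put $d=\sup_\lambda\dn(J_{\lambda+1}/J_\lambda)$.
\begin{description}
\item[(i)] If $E$ is unital and nuclear, and $d\leq n<\infty$, then
$\epsilon_n(\F,0)=\epsilon_n(\F,J)$ for every finite set $\F\subseteq E$.
\item[(ii)] We have $\dn J=d$ and
$$ \dn E=\max\{\dn J,\ \dn B\}. $$
\end{description}
\end{theo}
\begin{proof}
(i) By Proposition \ref{lifting}, it suffices to check that each subquotient has
property $(P_n)$. For those of real rank zero this is Theorem \ref{rrzero}. Any
other subquotient is simple and is not an AF algebra. Hence $n\geq1$, and this
subquotient is non-elementary. Having finite nuclear dimension, it is $\Z$-stable
\cite{win,tik}, and Theorem \ref{simple} applies.

(ii) Nuclear dimension does not increase on passing to ideals and quotients
\cite{wz}, so $\dn E\geq\dn J\geq d$ and $\dn E\geq\dn B$. We claim that
$\dn E\leq n$, where $n=\max\{d,\dn B\}$. We may assume that $n$ is finite. Then $E$
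is nuclear, since nuclearity is preserved by extensions and increasing unions.
Adjoining a unit does not change the nuclear dimension \cite[Remark 2.11]{wz}, so
we may also assume that $E$ is unital. Now $\epsilon_n(\F,J)=0$ for every $\F$,
because $\dn B\leq n$. By (i), $\id_E\in\Col_n(E,E)$, which proves the claim.
Applying it with $E=J$ as well, we obtain both assertions.
\end{proof}

\begin{coro}\label{rrcoro}
Formula {\em (\ref{max})} holds for every extension of separable $C^*$-algebras in
which the ideal has real rank zero or has only finitely many ideals. If the ideal
is an AF algebra, then $\dn E=\dn B$. In particular, a separable $C^*$-algebra of
operators on a Hilbert space has the same nuclear dimension as its image in the
Calkin algebra.
\end{coro}

\begin{coro}\label{trichotomy}
Let $E$ be a separable $C^*$-algebra whose ideals satisfy the descending chain
condition; for instance, let $E$ have finitely many ideals. Then $\dn E$ is the
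supremum of the nuclear dimensions of the simple subquotients of $E$, and
$$ \dn E\in\{0,1,\infty\}. $$
It is finite if and only if each simple subquotient is nuclear and is either
elementary or $\Z$-stable.
\end{coro}
\begin{proof}
Every nonzero quotient of $E$ has a minimal nonzero ideal, which is simple. So $E$
has a composition series with simple subquotients, and Theorem \ref{main} applies
with $J=E$. For simple algebras, the remaining assertions are the results of
\cite{win,tik,cetww,ce}.
\end{proof}


\section{Doubles and suspensions}

We return to the constructions of \cite{hs}. Let $A$ be a separable unital
$C^*$-algebra, let $J$ be an ideal of $A$, and let $\pi:A\ra B=A/J$ be the quotient
map. For an automorphism $\beta$ of $B$, the double $A\oplus_\beta A$ consists of
the pairs $(x,y)\in A\oplus A$ with $\pi(x)=\beta\pi(y)$. It is an extension of $B$
by $J\oplus J$. The quantum double suspension $\Sigma^2A$ is an extension of
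$C(S^1)$ by $A\otimes\K$. Theorem \ref{main} gives the following at once.

\begin{coro}\label{doubles}
If $J$ is admissible, then $\dn(A\oplus_\beta A)=\dn A$ for every $\beta$. If $A$
is admissible, then $\dn\Sigma^2A=\max\{\dn A,1\}$.
\end{coro}

The interior of the `even-dimensional' ball $B^{2n}_q$ is the algebra $\K$ of
compact operators. Therefore
$$ \dn C(S^{2n}_{q,\beta})=\dn C(B^{2n}_q)=\dn C(\partial B^{2n}_q) $$
for every automorphism $\beta$ of $C(\partial B^{2n}_q)$. Thus the mirror gluing,
which changes the stable isomorphism class of the sphere \cite{hs}, leaves its
dimension equal to that of the boundary.

\begin{rema}\label{open}
\rm Theorem \ref{main} does not answer \cite[Problem LXXXII]{stw} in full. It does
not cover ideals such as $C_0(\R)\otimes\K$, the interior of the `odd-dimensional'
balls. The hypothesis on $J$ is essential to our method at two points. In Lemma
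\ref{weights}, it places each colour of the ideal inside a finite dimensional
subalgebra. In Lemma \ref{comparison}, it guarantees that every nonzero positive
element of the ideal dominates all negligible ones. Neither is available when the
primitive ideal space of $J$ is a line.
\end{rema}

\begin{thebibliography}{99}

\bibitem{aap} C. A. Akemann, J. Anderson and G. K. Pedersen, {\em Excising states
of $C^*$-algebras}, Canad. J. Math. {\bf 38} (1986), 1239--1260.

\bibitem{arv} W. B. Arveson, {\em Subalgebras of $C^*$-algebras}, Acta Math.
{\bf 123} (1969), 141--224.

\bibitem{bbstww} J. Bosa, N. P. Brown, Y. Sato, A. Tikuisis, S. White and W. Winter,
{\em Covering dimension of $C^*$-algebras and 2-coloured classification}, Mem. Amer.
Math. Soc. {\bf 257} (2019), no. 1233.

\bibitem{bw} L. Brake and W. Winter, {\em The Toeplitz algebra has nuclear dimension
one}, Bull. London Math. Soc. {\bf 51} (2019), 554--562.

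\bibitem{bp} L. G. Brown and G. K. Pedersen, {\em $C^*$-algebras of real rank zero},
J. Funct. Anal. {\bf 99} (1991), 131--149.

\bibitem{ce} J. Castillejos and S. Evington, {\em Nuclear dimension of simple stably
projectionless $C^*$-algebras}, Anal. PDE {\bf 13} (2020), 2205--2240.

\bibitem{cetww} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter,
{\em Nuclear dimension of simple $C^*$-algebras}, Invent. Math. {\bf 224} (2021),
245--290.

\bibitem{che} M.-D. Choi and E. G. Effros, {\em The completely positive lifting
problem for $C^*$-algebras}, Ann. of Math. {\bf 104} (1976), 585--609.

\bibitem{ct} P. Easo et al., {\em The Cuntz--Toeplitz algebras have nuclear
dimension one}, J. Funct. Anal. {\bf 279} (2020), 108690.

\bibitem{ers} G. A. Elliott, L. Robert and L. Santiago, {\em The cone of lower
semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. {\bf 133} (2011), 969--1005.

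\bibitem{ev} S. Evington, {\em Nuclear dimension of extensions of
${\mathcal O}_\infty$-stable algebras}, arXiv:2012.03650.

\bibitem{efs} S. Evington, G. Faurot and C. Schafhauser, {\em The nuclear dimension
of extensions and graph $C^*$-algebras}, arXiv:2611.03082.

\bibitem{ensw} S. Evington, A. C. S. Ng, A. Sims and S. White, {\em Nuclear dimension
of extensions of commutative $C^*$-algebras by Kirchberg algebras}, arXiv:2409.12872.

\bibitem{gt} R. Gardner and A. Tikuisis, {\em The nuclear dimension of extensions of
commutative $C^*$-algebras by the compact operators}, arXiv:2202.04695.

\bibitem{haa} U. Haagerup, {\em Quasitraces on exact $C^*$-algebras are traces},
C. R. Math. Acad. Sci. Soc. R. Can. {\bf 36} (2014), 67--92.

\bibitem{hs} J. H. Hong and W. Szyma\'nski, {\em Noncommutative balls and mirror
quantum spheres}, arXiv:math/0701799.

\bibitem{kr} E. Kirchberg and M. R{\o}rdam, {\em Central sequence $C^*$-algebras and
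tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. {\bf 695}
(2014), 175--214.

\bibitem{kw} E. Kirchberg and W. Winter, {\em Covering dimension and
quasidiagonality}, Internat. J. Math. {\bf 15} (2004), 63--85.

\bibitem{lin} H. Lin, {\em Almost commuting selfadjoint matrices and applications},
Fields Inst. Commun. {\bf 13} (1997), 193--233.

\bibitem{lor} T. A. Loring, {\em Lifting solutions to perturbing problems in
$C^*$-algebras}, Fields Inst. Monogr. {\bf 8}, Amer. Math. Soc., 1997.

\bibitem{ms} H. Matui and Y. Sato, {\em Strict comparison and $\Z$-absorption of
nuclear $C^*$-algebras}, Acta Math. {\bf 209} (2012), 179--196.

\bibitem{oai} OpenAI, {\em Nuclear dimension and Jiang--Su stability without
elementary subquotients}, preprint, 2026, github.com/openai/math.

\bibitem{ror} M. R{\o}rdam, {\em The stable and the real rank of $\Z$-absorbing
$C^*$-algebras}, Internat. J. Math. {\bf 15} (2004), 1065--1084.

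\bibitem{rst} E. Ruiz, A. Sims and M. Tomforde, {\em The nuclear dimension of graph
$C^*$-algebras}, arXiv:1312.0507.

\bibitem{stw} C. Schafhauser, A. Tikuisis and S. White, {\em Nuclear $C^*$-algebras:
99 problems}, arXiv:2506.10902.

\bibitem{tik} A. Tikuisis, {\em Nuclear dimension, $\Z$-stability, and algebraic
simplicity for stably projectionless $C^*$-algebras}, Math. Ann. {\bf 358} (2014),
729--778.

\bibitem{tw} A. S. Toms and W. Winter, {\em Strongly self-absorbing $C^*$-algebras},
Trans. Amer. Math. Soc. {\bf 359} (2007), 3999--4029.

\bibitem{voi} D. Voiculescu, {\em A note on quasi-diagonal $C^*$-algebras and
homotopy}, Duke Math. J. {\bf 62} (1991), 267--271.

\bibitem{win} W. Winter, {\em Nuclear dimension and $\Z$-stability of pure
$C^*$-algebras}, Invent. Math. {\bf 187} (2012), 259--342.

\bibitem{wz0} W. Winter and J. Zacharias, {\em Completely positive maps of order
zero}, M\"unster J. Math. {\bf 2} (2009), 311--324.

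\bibitem{wz} W. Winter and J. Zacharias, {\em The nuclear dimension of
$C^*$-algebras}, Adv. Math. {\bf 224} (2010), 461--498.

\bibitem{zh} S. Zhang, {\em A property of purely infinite simple $C^*$-algebras},
Proc. Amer. Math. Soc. {\bf 109} (1990), 717--720.

\end{thebibliography}

\end{document}
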